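\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{claim}{theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}

\title[Real Schubert calculus on Kac-Moody flag varieties]{Real Schubert calculus on Kac-Moody flag varieties: the geometry of unique rectification in $d$-complete posets}
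\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
E.~Mukhin, V.~Tarasov, and A.~Varchenko (2009) proved that real osculating Schubert problems on Grassmannians are transverse with all solutions real, and K.~Purbhoo (2010) identified the resulting monodromy with jeu de taquin. We extend both theorems to the flag varieties $G/P$ of all symmetrizable Kac-Moody groups. Every point of $G/P$ has a Wronskian, and we show that the point is real whenever its Wronskian has only real roots. Our main result is reality and transversality for every osculating Schubert problem that satisfies one numerical condition. This condition holds for all $\Lambda$-minuscule problems. We deduce a classification-free proof of unique rectification of standard tableaux in $d$-complete posets, as requested by R.~Proctor, and the Kac-Moody Littlewood-Richardson rule conjectured by P.-E.~Chaput and N.~Perrin (2012).
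\end{abstract}

\maketitle

\section{Introduction}

M.-P.~Sch\"utzenberger's proof \cite{Sch77} of the Littlewood-Richardson rule rests on the fact that the jeu de taquin rectification of a standard Young tableau does not depend on the order of the slides. This fact has since been placed in two wider settings. R.~Proctor \cite{Pro09} showed that it persists in the \emph{$d$-complete posets}, which come from Kac-Moody groups. K.~Purbhoo \cite{Pur10a} showed that, for Young diagrams, it follows from a theorem of real algebraic geometry, the former Shapiro-Shapiro conjecture. The purpose of this paper is to prove that geometric theorem for Kac-Moody flag varieties.

Let $G$ be a complex symmetrizable Kac-Moody group with Weyl group $W$. Let $\Lambda=\sum\Lambda_i\omega_i$ be a dominant integral weight, with parabolic subgroup $P$ and irreducible module $V(\Lambda)$, and put $X=G/P$. Each minimal coset representative $w\in W^P$ indexes a Schubert variety $X_w$ of dimension $\ell(w)$, an opposite Schubert variety $X^w$ of codimension $\ell(w)$, and a class $\sigma_w\in H^\star(X)$. Write $\sigma_u\sigma_v=\sum_w c_{u,v}^w\sigma_w$.

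Let $e=\sum e_i$ be the sum of the positive Chevalley generators. For $t\in\CC$, the {\bf osculating Schubert varieties} at $t$ are the translates $X^u(t)\coloneqq\exp(-te)X^u$. The {\bf Wronskian} of $x=gP$ is the polynomial
\[
\Wr_x(t)\coloneqq\langle v_\Lambda^*,\ \exp(te)\,g\,v_\Lambda\rangle,
\]
where $v_\Lambda^*$ extracts the coefficient of the highest weight vector $v_\Lambda$. It is defined up to a scalar. When $X$ is a Grassmannian, viewed as a variety of spaces of polynomials, this is the classical Wronskian.

\begin{theorem}\label{thm:real}
If all roots of $\Wr_x$ are real, then $x$ is a real point of $X$.
\end{theorem}

Let $\hgt$ be the height function on the root lattice, and set $\delta(w)\coloneqq\hgt(\Lambda-w\Lambda)$. We call a list $(u_1,\dots,u_k;w)$ of elements of $W^P$ a {\bf balanced} Schubert problem if
\[
\ell(u_1)+\dots+\ell(u_k)=\ell(w)\qquad\text{and}\qquad\delta(u_1)+\dots+\delta(u_k)=\delta(w).
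\]
The first equation only says that the expected dimension is zero. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(u_1,\dots,u_k;w)$ be balanced, and let $t_1,\dots,t_k$ be distinct real numbers. Then the intersection
\[
X_w\cap X^{u_1}(t_1)\cap\dots\cap X^{u_k}(t_k)
\]
is transverse and all of its points are real. The number of points is the coefficient of $\sigma_w$ in $\sigma_{u_1}\cdots\sigma_{u_k}$.
\end{theorem}

On a Grassmannian $\delta=\ell$, and Theorem~\ref{thm:main} is the theorem of E.~Mukhin, V.~Tarasov, and A.~Varchenko \cite{MTV09a,MTV09b}; see also \cite{EG02,LP21,KP23}. Purbhoo \cite{Pur10b} deduced from it the case of maximal orthogonal Grassmannians. The second equation cannot be dropped, since the unrestricted statement already fails on a flag variety of $\mathrm{SL}_4$ and on Lagrangian Grassmannians \cite{Sot10}. In simply-laced finite type, a problem with nonzero intersection number is balanced exactly when it is \emph{Levi-movable} in the sense of P.~Belkale and S.~Kumar \cite[Theorem~15]{BK06}. For $P=B$, we find that a balanced problem has at most one solution (Corollary~\ref{cor:GB}). This extends to Kac-Moody groups a bound of L.~Francone and N.~Ressayre \cite{FR23}.

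An element $w\in W^P$ is {\bf $\Lambda$-minuscule} if $\delta(w)=\ell(w)$. The elements of $W^P$ below such a $w$ are again $\Lambda$-minuscule, so every zero-dimensional Schubert problem on $X_w$ is balanced. These elements correspond to the order ideals of a poset $\mathcal{P}_w$, and the posets that arise are the $d$-complete posets \cite{Pro99,Ste01}.

\begin{theorem}\label{thm:jdt}
Let $w$ be $\Lambda$-minuscule, and let $\lambda\subseteq\nu$ and $\mu$ be order ideals of $\mathcal{P}_w$.
\begin{enumerate}
\item Every standard tableau of shape $\nu/\lambda$ has exactly one rectification.
\item For each standard tableau $S$ of shape $\mu$, the number of standard tableaux of shape $\nu/\lambda$ that rectify to $S$ is $c_{\lambda,\mu}^\nu$.
\end{enumerate}
\end{theorem}

Part (1) is Proctor's theorem. His proof goes through the fifteen families of irreducible $d$-complete posets, and he asked for an algebraic explanation \cite[\textsection1]{Pro09}. In ours, tableaux label the solutions of a Schubert problem, and rectification moves one point of osculation to infinity. Part (2) was conjectured by P.-E.~Chaput and N.~Perrin, who proved it case by case for slant-finite-dimensional $w$ \cite{CP12}. Their $\Lambda$-cominuscule conjecture also follows (Remark~\ref{rem:cominuscule}). Part (2) is the case $|\nu|=|\lambda|+|\mu|$ of the $K$-theoretic conjecture of R.~Ilango, O.~Pechenik, and M.~Zlatin \cite{IPZ18}, which was our starting point. We do not treat increasing tableaux or the other cases of that conjecture.

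The proof of Theorem~\ref{thm:main} sends a point of the intersection to a solution of the Bethe equations for the Langlands dual of a \emph{Levi factor} of $P$. The minimality of coset representatives makes every weight in these equations dominant. The core of the paper is then Theorem~\ref{thm:rigid}, which says that such solutions are real and rigid, even when their roots collide. In finite type, the corresponding statement about opers is due to B.~Feigin, E.~Frenkel, and L.~Rybnikov \cite{FFR10,Ryb20}. Their proofs use the higher Gaudin Hamiltonians of a semisimple Lie algebra. We use instead Varchenko's formula for the norm of a Bethe vector \cite{Var06}, together with a local analysis of the collisions.

The sections are arranged as follows. Section~\ref{sec:wronskians} fixes notation and develops the basic properties of Wronskians. Section~\ref{sec:bethe} treats Bethe solutions without collisions, and Section~\ref{sec:rigid} treats collisions. In Section~\ref{sec:schubert}, we prove Theorems~\ref{thm:real} and~\ref{thm:main}. In Section~\ref{sec:jdt}, we turn to $d$-complete posets and prove Theorem~\ref{thm:jdt}.

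\section{Schubert cells, towers, and Wronskians}\label{sec:wronskians}

Write the Cartan matrix as $A=(a_{ij})_{i,j\in I}$, with the convention $a_{ij}=\langle\alpha_i,\alpha_j^\vee\rangle$. Fix $d_i>0$ such that $b_{ij}\coloneqq d_ia_{ij}$ is symmetric. We take $G$ to be completed in the positive direction, as in \cite[Chapter~6]{Kum02}. Thus the Borel subgroup $B$ has a pro-unipotent radical $U$, which contains $\exp(te)$. Let $U^-$ be the subgroup generated by the negative real root subgroups. We write $\mathfrak{g},\mathfrak{p},\mathfrak{b},\mathfrak{n}$ for the completed Lie algebras of $G,P,B,U$, and $\mathfrak{n}^-$ for the sum of the negative root spaces.

We use the following standard facts; see \cite[Chapters~6, 7, and 11]{Kum02} and \cite{KN98}.
\begin{enumerate}
\item[(G.1)] $X$ is the disjoint union of the cells $X_w^\circ=UwP/P$, and also of the opposite cells $X^u_\circ=U^-uP/P$. If $X_w^\circ\cap X^u_\circ$ is nonempty, it has pure dimension $\ell(w)-\ell(u)$. The tangent space to $X^u_\circ$ at $gP$ is the image of $\mathfrak{n}^-$ in $\mathfrak{g}/\Ad(g)\mathfrak{p}$, and has codimension $\ell(u)$.
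\item[(G.2)] The class $\sigma_u$ is represented by $X^u$. Thus $[X_w\cap X^u]=\sum_vc_{u,v}^w[X_v]$. If $X_w$ and translates of $X^{u_1},\dots,X^{u_k}$ meet transversally in finitely many points, all lying in the open cells, then the number of points is the coefficient of $\sigma_w$ in $\prod\sigma_{u_j}$.
\end{enumerate}

Put $\bar s_i=\exp(-e_i)\exp(f_i)\exp(-e_i)$ and $n_i(c)=\exp(ce_i)\bar s_i$. For a reduced word $\bi=(i_1,\dots,i_\ell)$ of $w$, put $n_\bi(c)=n_{i_1}(c_1)\cdots n_{i_\ell}(c_\ell)$ and $\bar w=n_\bi(0)$. Then $n_\bi(c)\in U\bar w$. The map $c\mapsto n_\bi(c)B$ is an isomorphism $\CC^\ell\to UwB/B$ defined over $\mathbb{R}$. If $w\in W^P$, this cell projects isomorphically onto $X_w^\circ$.

Write $\Delta_\Lambda(g)=\langle v_\Lambda^*,gv_\Lambda\rangle$ and $\Delta_i=\Delta_{\omega_i}$, so that $\Delta_\Lambda=\prod\Delta_i^{\Lambda_i}$. Let $\Delta(g)$ be the tuple $(\Delta_i(g))_{i\in I}$.

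A {\bf pair} $(T,y)$ consists of two $I$-tuples of holomorphic functions of $t$, none identically zero. For a pair, set
\[
\varphi_i\coloneqq T_i\prod_{j}y_j^{-a_{ij}}\qquad\text{and}\qquad Q_i\coloneqq y_i^2\varphi_i=T_i\prod_{j\neq i}y_j^{-a_{ij}}.
\]
Write $\{f,g\}=fg'-f'g$. The next definition is the reproduction procedure of Mukhin and Varchenko \cite{MV04}.

\begin{definition}
A {\bf tower} for $T$ along a word $(i_1,\dots,i_\ell)$ is a sequence of tuples $y^0,\dots,y^\ell$ such that $y^k$ differs from $y^{k-1}$ only in the entry $i=i_k$, and
\[
\{y_i^{k-1},y_i^k\}=Q_i(T,y^{k-1}).
\]
Equivalently, the {\bf $k$th ratio} $g_k\coloneqq y_i^k/y_i^{k-1}$ is a primitive of $\varphi_i(T,y^{k-1})$.
\end{definition}

The {\bf gauge transformation} by a tuple $h$ replaces each $y_i$ by $h_iy_i$ and each $T_i$ by $T_i\prod_jh_j^{a_{ij}}$. It preserves the $\varphi_i$, and so carries towers to towers.

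Let $F$ be a tuple of nonzero holomorphic functions on a disc centered at $p$. Let $\gamma_F(t)\in U$ be the solution of $\gamma'=(\sum F_ie_i)\gamma$ with $\gamma(p)=1$. When every $F_i=1$, it is $\exp((t-p)e)$. The following is a form of an identity of S.~Fomin and A.~Zelevinsky \cite[Theorem~1.17]{FZ99}.

\begin{lemma}\label{lem:tower}
Let $g$ lie in the subgroup generated by $U$ and $U^-$. Then the tuples
\[
y^k(t)=\Delta\big(\gamma_F(t)\,g\,n_{i_1}(c_1)\cdots n_{i_k}(c_k)\big)
\]
satisfy the equations of a tower for $F$.
\end{lemma}
\begin{proof}
It is enough to treat one step. Let $v=v_{\omega_i}$. The element $n_i(c)$ fixes $v_{\omega_j}$ for $j\neq i$, and sends $v$ to $f_iv+cv$. Since $v^*e_j=0$ for $j\ne i$, we have
\[
\{y_i^0,y_i^1\}=F_i\,\big\langle v^*\otimes v^*e_i,\ \gamma_Fg\,(v\otimes f_iv-f_iv\otimes v)\big\rangle.
\]
The vector $v\otimes f_iv-f_iv\otimes v$ is a highest weight vector, on which $v^*\otimes v^*e_i$ takes the value $1$. Its weight $2\omega_i-\alpha_i$ agrees with $-\sum_{j\ne i}a_{ij}\omega_j$ on all coroots. Hence the bracket equals $\prod_{j\neq i}\Delta_j(\gamma_Fg)^{-a_{ij}}$.
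\end{proof}

For $t_0$ in the disc, let $\hgt_{F,t_0}$ be the additive function on the root lattice that sends $\alpha_j$ to $1+\ord_{t_0}F_j$.

\begin{lemma}\label{lem:order}
\leavevmode
\begin{enumerate}
\item If all weights occurring in $\xi\in V(\Lambda)$ are $\leq\mu$, then $\langle v_\Lambda^*,\gamma_F(t)\xi\rangle$ vanishes at $p$ to order at least $\hgt_{F,p}(\Lambda-\mu)$.
\item If $\gamma_F(t_0)g\in U^-zB$ with $z\in W$, then $\ord_{t_0}\Delta_\Lambda(\gamma_F(t)g)=\hgt_{F,t_0}(\Lambda-z\Lambda)$.
\item If $g\in U\bar z$, then $\Delta_\Lambda(\exp(te)g)$ is a polynomial of degree $\hgt(\Lambda-z\Lambda)$. Its leading coefficient is positive and independent of $g$. For $g=\bar z$, it is a monomial.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand $\gamma_F$ in iterated integrals. Its component of weight $\beta$ vanishes at $p$ to order at least $\hgt_{F,p}(\beta)$, and the coefficient in that order depends only on the leading terms of the $F_j$. This gives (1).

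For (2), we may recenter so that $t_0=p$. Now $gv_\Lambda$ is a nonzero multiple of $\bar zv_\Lambda$ plus terms of lower weight. So we may assume that $g=\bar z$ and that each $F_j$ is a monomial in $t-p$. Then each $\Delta_i(\gamma_F\bar z)$ is a multiple of the predicted monomial. The multiple is nonzero by Lemma~\ref{lem:tower} and induction on $\ell(z)$.

When $F=1$, the same induction shows that the multiple is positive, because $\{t^a,t^b\}=(b-a)t^{a+b-1}$ and the degrees increase along a reduced word. For $g\in U\bar z$, the vector $gv_\Lambda$ is $\bar zv_\Lambda$ plus terms of higher weight, and (3) follows.
\end{proof}

In particular, we obtain the analogue of a result of D.~Eisenbud and J.~Harris \cite{EH83}.

\begin{corollary}\label{cor:roots}
If $x\in X_w^\circ$, then $\deg\Wr_x=\delta(w)$. If $x\in X^u_\circ(p)$, then $\ord_p\Wr_x=\delta(u)$. \qed
\end{corollary}

\begin{lemma}\label{lem:recover}
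\leavevmode
\begin{enumerate}
\item In Lemma~\ref{lem:tower}, every tower for $F$ along $\bi$ that starts at $y^0$ comes from exactly one $c$.
\item If $\bi$ is reduced, then $c$ is determined by the polynomials $\Delta(\exp(te)n_\bi(c))$.
\end{enumerate}
\end{lemma}
\begin{proof}
A primitive is unique up to an additive constant, and changing $c_k$ changes $g_k$ by that constant. This is (1). In (2), let $i=i_\ell$. By Lemma~\ref{lem:order}(3), we have $\deg y_i^{\ell-1}<\deg y_i^\ell$. On polynomials of degree less than $\deg y_i^\ell$, the map $f\mapsto\{f,y_i^\ell\}$ is injective, as one sees from leading terms. So $y^\ell$ determines $y^{\ell-1}$, and inductively the whole tower. Now apply (1).
\end{proof}

Lemmas~\ref{lem:tower}, \ref{lem:order}(1), \ref{lem:order}(3), and~\ref{lem:recover} hold, with the same proofs, over the dual numbers $\CC[\eps]$. There we may also replace $g$ in Lemma~\ref{lem:tower} by $(1+\eps\xi)g$ with $\xi\in\mathfrak{n}^-$.

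\begin{example}
Let the Dynkin diagram be a simply-laced rooted tree, and let $\Lambda$ be the fundamental weight of the root. Let $\bi$ list each vertex once, with children before parents. This is a word for a $\Lambda$-minuscule element $w$, and $\mathcal{P}_w$ is the tree. In the tower starting at $y^0=1$, the polynomial at each vertex is an antiderivative of the product of the polynomials at its children. The Wronskian is the polynomial at the root. On $X_w^\circ$, Theorem~\ref{thm:real} is therefore an iteration of Rolle's theorem.
\end{example}

\section{Simple solutions of the Bethe equations}\label{sec:bethe}

In this section, $(T,y)$ is a pair of tuples of polynomials. Write $\Pi=\prod y_i$ and $N=\deg\Pi$. We say that the pair is {\bf simple} if $\Pi$ is squarefree and coprime to every $T_i$. In that case, list the roots of $\Pi$ as $s_1,\dots,s_N$, and say that $s_r$ has {\bf color} $i(r)$ if it is a root of $y_{i(r)}$. Set
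\[
B_r\coloneqq\Big(\frac{y_i''}{y_i'}-\frac{Q_i'}{Q_i}\Big)(s_r)\quad\text{for } i=i(r),\qquad\qquad H\coloneqq\det\Big(\frac{\partial B_r}{\partial s_q}\Big).
\]
A {\bf simple solution} is a simple pair satisfying the {\bf Bethe equations} $B_1=\dots=B_N=0$. These equations say that the $\varphi_i$ have no residues.

The next proposition rests on the results of V.~Schechtman and Varchenko \cite{SV91,Var06}, and the way it derives reality from positivity follows \cite{MTV09a,Var11}. We include a proof.

\begin{proposition}\label{prop:positive}
Let $(T,y)$ be a simple solution with $y$ monic and $H\ne0$. If all roots of the $T_i$ are real, then $y$ has real coefficients and $H>0$.
\end{proposition}
\begin{proof}
Let $z_1,\dots,z_K$ be the distinct roots of $\prod T_i$. Put $m_{rk}=d_{i(r)}\ord_{z_k}T_{i(r)}$, and abbreviate $b_{i(r)i(q)}$ to $b_{rq}$. Then
\[
d_{i(r)}B_r(s)=\sum_{q\ne r}\frac{b_{rq}}{s_r-s_q}-\sum_k\frac{m_{rk}}{s_r-z_k}.
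\]
For two lists $s,s'$ of roots with the same colors, let $M(s,s')$ be the matrix of the quadratic form
\[
\sum_{r,k}\frac{m_{rk}\,x_r^2}{(s_r-z_k)(s_r'-z_k)}-\sum_{r<q}\frac{b_{rq}\,(x_r-x_q)^2}{(s_r-s_q)(s_r'-s_q')}.
\]
Then $\det M(s,s)=H\prod_rd_{i(r)}$. Moreover, the $r$th entry of $M(s,s')(s-s')$ is $d_{i(r)}(B_r(s)-B_r(s'))$. Hence
\begin{equation}\label{eq:orthogonal}
\det M(s,s')=0\quad\text{if $s\neq s'$ both solve the Bethe equations.}
\end{equation}

Consider the Langlands dual Kac-Moody algebra, with generators normalized by $[\check e_i,\check f_j]=\delta_{ij}\check h_i$ and $[\check h_i,\check f_j]=-b_{ij}\check f_j$. Let $L_k$ be an irreducible module with highest weight vector $v_k$, on which $\check h_i$ acts by $d_i\ord_{z_k}T_i$. It is integrable. By \cite[Theorem~11.7]{Kac90}, its contravariant bilinear form $S$ is positive definite on real vectors. The same then holds for the product form $S$ on $\bigotimes_kL_k$.

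For a list $\br=(r_1,\dots,r_n)$ of distinct indices, set
\[
\langle\br\mid z\rangle=\frac{1}{(s_{r_1}-s_{r_2})\cdots(s_{r_{n-1}}-s_{r_n})(s_{r_n}-z)},\qquad\check f_\br=\check f_{i(r_1)}\cdots\check f_{i(r_n)}.
\]
For a set $E$ of indices, let $\Omega^k_E=\sum\langle\br\mid z_k\rangle\check f_\br v_k$, summed over the orderings $\br$ of $E$. The {\bf Bethe vector} is $\Omega(s)=\sum\Omega^1_{E_1}\otimes\dots\otimes\Omega^K_{E_K}$, summed over the decompositions $\{1,\dots,N\}=E_1\sqcup\dots\sqcup E_K$.

\begin{claim}\label{claim:gram}
$S(\Omega(s),\Omega(s'))=\sum_\pi\det M(s,\pi s')$, where $\pi$ runs over the color-preserving permutations.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:gram}]
Insert a new index $r$ into $\br$ in all positions before a given entry $q$. The resulting brackets telescope, and their sum is $\langle\br\mid z\rangle/(s_r-s_q)$. The sum over all positions is $\langle\br\mid z\rangle/(s_r-z)$. We use this twice.

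First, commuting $\check e_i$ past the factor of $\check f_\br$ indexed by $r$, where $i(r)=i$, contributes $m_{rk}-\sum_qb_{rq}$, with $q$ running over the later entries. Hence
\[
\check e_i\,\Omega_E^k=\sum_{r\in E,\ i(r)=i}\Big(\frac{m_{rk}}{s_r-z_k}-\sum_{q\in E\setminus r}\frac{b_{rq}}{s_r-s_q}\Big)\Omega^k_{E\setminus r}.
\]
Iterating, we find
\[
S\big(\check f_\br v_k,\Omega^k_{E}(s')\big)=\sum_\pi\prod_{r\in\br}\Big(\frac{m_{rk}}{s'_{\pi r}-z_k}-\sum_{q\text{ after }r}\frac{b_{rq}}{s'_{\pi r}-s'_{\pi q}}\Big),
\]
where $\pi$ runs over the color-preserving bijections from $\br$ to $E$. A term of the expanded product assigns to each $r$ a parent, which is either $z_k$ or a later entry. It is therefore a tree rooted at $z_k$.

Second, fix such a tree. By induction on removing leaves, the sum of $\langle\br\mid z_k\rangle$ over the orderings in which each index precedes its parent is $\prod_r(s_r-s_{\mathrm{parent}(r)})^{-1}$, where we read $z_k$ for the coordinate of the root.

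Thus $S(\Omega(s),\Omega(s'))$ is a sum over $\pi$ and over forests rooted at $z_1,\dots,z_K$. Each edge is weighted by the corresponding coefficient of the quadratic form defining $M(s,\pi s')$. The claim now follows from the matrix-tree theorem.
\end{proof}

By the claim and \eqref{eq:orthogonal}, $S(\Omega(s),\Omega(s))=\det M(s,s)\neq0$, so $\Omega(s)\ne0$. Since the $z_k$ are real, the conjugate $\bar s$ is also a solution, and $\Omega(\bar s)=\overline{\Omega(s)}$. Therefore $\sum_\pi\det M(s,\pi\bar s)>0$. By \eqref{eq:orthogonal}, we must have $\pi\bar s=s$ for some $\pi$, so $y$ is real. This $\pi$ is unique, so the sum equals $\det M(s,s)$, and $H>0$.
\end{proof}

We say that $(T,y)$ is {\bf dominant} if $\deg\varphi_i\geq0$ for all $i$. This depends only on the degrees of $T$ and $y$. The proof of the next proposition uses the notion of fertility from \cite{MV04} and a bilinear form of the Bethe equations from \cite{MV13}.

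\begin{proposition}\label{prop:finite}
Fix $T$ and a vector of degrees $n=(n_i)$ that is dominant for $T$. There are only finitely many monic tuples $y$ of degree $n$ such that $(T,y)$ is a limit of simple solutions $(\tilde T,\tilde y)$ with $\tilde y$ monic of degree $n$ and $\deg\tilde T$ bounded.
\end{proposition}
\begin{proof}
We show that these $y$ lie in a projective variety contained in an affine space. For this, we consider polynomials up to scalars.

Call every pair {\bf $0$-fertile}. Call a pair {\bf $k$-fertile} if, for each $i$, there is a pencil of polynomials that contains $y_i$, has Wronskian proportional to $Q_i$, and is such that replacing $y_i$ by any member gives a $(k-1)$-fertile pair. The members of such a pencil have exactly two different degrees, which sum to $\deg Q_i+1$. So the pencil ranges over a Grassmannian of bounded size. It follows by induction on $k$ that, for any bound on degrees, the $k$-fertile pairs form a Zariski closed subset of a product of projective spaces.

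We claim that simple solutions are $k$-fertile for all $k$. Since $\varphi_i$ has no residues, it has a rational primitive $g$, and $y_i$ and $gy_i$ span a pencil with Wronskian $Q_i$. The pencil has no base point, because $y_i$ and $Q_i$ are coprime. So replacing $y_i$ by a general member gives a simple pair. This pair satisfies the equations of color $i$, since its $\varphi_i$ is again a derivative. It satisfies those of color $j\ne i$ as well. Indeed, if $a_{ji}\neq0$, then $Q_i$ vanishes at each root of $y_j$, so the old and new $y_i$ have the same logarithmic derivative there. By induction, the general member gives a $(k-1)$-fertile pair, and by closedness every member does. This proves the claim. By closedness again, the limits in the proposition are $k$-fertile for all $k$.

Next, consider the rational function
\[
\Theta(T,y)=\sum_id_i\Big(\frac{y_i''}{y_i}-\frac{T_i'y_i'}{T_iy_i}\Big)+\sum_{i<j}b_{ij}\frac{y_i'y_j'}{y_iy_j}.
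\]
For a simple pair, its residue at $s_r$ is $d_{i(r)}B_r$. So $\Theta\prod T_i$ is a polynomial for simple solutions, and hence for their limits. At infinity, $\Theta=q(\deg y)\,t^{-2}+O(t^{-3})$, where
\[
q(n)=\tfrac12\sum_{i,j}b_{ij}n_in_j-\sum_id_i(\deg T_i+1)n_i.
\]
Let $\mathcal{A}$ be the finite-dimensional affine space of rational functions that have denominator $\prod T_i$ and expansion $q(n)t^{-2}+O(t^{-3})$. Let $Z\subseteq\prod_i\PP(\CC[t]_{\leq n_i})$ be the set of $y$ such that $(T,y)$ is $k$-fertile for all $k$ and $\Theta(T,y)\in\mathcal{A}$. Then $Z$ is Zariski closed and contains all the limits in question. It remains to show that each $y\in Z$ has degree exactly $n$.

Let $y\in Z$, so that $q(\deg y)=q(n)$. If $\deg\varphi_i<0$ for some $i$, then the other degree $\deg Q_i+1-\deg y_i$ in the $i$th pencil is smaller than $\deg y_i$. Replace $y_i$ by the member of that degree. This preserves fertility. It also preserves $q(\deg y)$, because the dependence of $q$ on $m=\deg y_i$ is through $d_im(m-\deg Q_i-1)$. After finitely many such steps, we reach a dominant degree vector $n'\leq\deg y\leq n$ with $q(n')=q(n)$. Write $\kappa_i,\kappa_i'\geq0$ for the degrees of $\varphi_i$ at $n$ and at $n'$. Then
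\[
0=q(n')-q(n)=\sum_id_i(n_i-n_i')\Big(\frac{\kappa_i+\kappa_i'}{2}+1\Big),
\]
so $n'=n$, as desired.
\end{proof}

\section{Collisions and rigidity}\label{sec:rigid}

The pairs that come from Schubert problems need not be simple. Their collisions are, however, of a controlled type, indexed by Weyl group elements as in \cite{Fre04}.

\begin{definition}\label{def:regular}
Let $(T,y)$ be a pair of tuples of polynomials, with $y$ monic. It is {\bf regular} if, at each root $p$ of $\Pi$, there is a tower $y^0,\dots,y^\ell=y$ of holomorphic germs for $T$, along a reduced word, such that no $y^0_i$ vanishes at $p$ and every ratio $g_k$ vanishes at $p$.

A {\bf regular deformation} is a tuple $y+\eps\dot y$ with $\deg\dot y_i<\deg y_i$ that, at each such $p$, is the top of a tower for $T$ over $\CC[\eps]$ whose reduction is a tower as above.
\end{definition}

The existence of these towers is unaffected by multiplying the $T_i$ or the $y_i$ by invertible constants, since one can rescale a tower from the top down.

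\begin{theorem}\label{thm:rigid}
Let $(T,y)$ be regular and dominant, and suppose that all roots of the $T_i$ are real. Then $y$ is real, and every regular deformation has $\dot y=0$.
\end{theorem}
\begin{proof}
We may assume $N>0$. We place $(T,y)$ in a smooth family whose general member is a simple solution, and show that $H$ is essentially the Jacobian of this family.

Fix a regular deformation (possibly the trivial one) and its towers. For each root $p$ of $\Pi$, let $N_p$ be its multiplicity, and let $\bi_p$ be the word of its tower, of length $\ell_p$. Choose small disjoint closed discs $D_p$ centered at these roots. We require that the tower is defined near $D_p$, that $y^0$ has no zeros there, and that $p$ is the only point of $D_p$ where a $T_i$ or a $y_i$ can vanish.

The gauge transformation by $1/y^0$ turns the tower at $p$ into a tower for $F^p\coloneqq\varphi(T,y^0)$ that starts at $1$. By Lemma~\ref{lem:recover}(1), this is the tower of Lemma~\ref{lem:tower} for $g=1$ and some $c$. In fact $c=0$, since by Lemma~\ref{lem:order}(2) the ratios of the tower with $c=0$ also vanish at $p$. In the same way, the deformed tower becomes the tower with data $F^p(1+\eps\dot\psi^p)$ and $\eps\dot c^p$, for some $\dot\psi^p$ and $\dot c^p$.

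Let $\mathcal{E}_p$ be a finite-dimensional space of tuples of functions holomorphic near $D_p$, containing $\dot\psi^p$ and all tuples of polynomials of degree less than $2N_p$. Let $\mathcal{M}$ be a small ball around $0$ in $\prod_p(\mathcal{E}_p\times\CC^{\ell_p})$. For $(\psi,c)\in\mathcal{M}$, put
\[
Y^p(t)=\Delta\big(\gamma_{F^pe^{\psi^p}}(t)\,n_{\bi_p}(c^p)\big).
\]
Let $\hat y_i$ be the monic polynomial whose roots are the zeros of the $Y^p_i$ in the discs $D_p$, and let $\hat\Pi=\prod\hat y_i$. On $D_p$, a gauge transformation turns $(F^pe^{\psi^p},Y^p)$ into $(TR^p,\hat y)$, where $R^p$ is a tuple of nowhere vanishing functions. Let $R_i$ be the unique polynomial of degree less than $2N$ that is congruent to $R^p_i$ modulo $\hat\Pi^2$ on each $D_p$. We obtain a holomorphic map
\[
\Psi=(R,\hat y):\mathcal{M}\to\mathcal{R}\times\mathcal{Y}.
\]
Here $\mathcal{R}$ is the space of tuples of polynomials of degree less than $2N$, and $\mathcal{Y}$ is the space of monic tuples of the same degree as $y$. By construction,
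\begin{equation}\label{eq:tangent}
\Psi(0)=(1,y)\qquad\text{and}\qquad d\Psi_0(\dot\psi,\dot c)=(0,\dot y).
\end{equation}
We identify $(R,\hat y)$ with the pair $(TR,\hat y)$. Shrinking $\mathcal{M}$, we assume that $R$ has no zeros in the discs.

Say that such a pair is {\bf mild} if, at each root $t_0$ of $\hat\Pi$, one of the following holds:
\begin{enumerate}
\item[(M.0)] each $\hat y_i$ that vanishes at $t_0$ has a simple root there, and has $Q_i(t_0)\neq0$;
\item[(M.1)] for some $i$ and some $m\geq1$, the orders of $\hat y_i$ and $T_i$ are $m+1$ and $m$, and no other $\hat y_k$ vanishes;
\item[(M.2)] for some $i,j$ with $m\coloneqq-a_{ij}\geq1$, the orders of $\hat y_i$ and $\hat y_j$ are $m+1$ and $1$, no other $\hat y_k$ vanishes, and no $T_k$ vanishes.
\end{enumerate}

\begin{claim}\label{claim:codim}
Outside a subset of $\mathcal{M}$ of codimension at least $1$, the value of $\Psi$ is a simple solution. Outside a subset of codimension at least $2$, it is mild.
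\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:codim}]
For $t\in D_p$, let $z(t)\in W$ index the opposite cell of $G/B$ that contains $\gamma_{F^pe^{\psi^p}}(t)n_{\bi_p}(c^p)B$. For fixed $\psi$ and $t$, this point runs isomorphically over a Schubert cell as $c^p$ varies. By (G.1), the condition $\ell(z(t))\geq k$ has codimension at least $k$ in $\mathcal{M}$ for fixed $t$. The condition that it holds for some $t$ therefore has codimension at least $k-1$.

So outside codimension $2$, we have $\ell(z(p))\leq1$ and $\ell(z(t))\leq2$ for all $t$. Lemma~\ref{lem:order}(2) gives the orders of the $\hat y_i$. If $z(t_0)=s_js_i$ with $a_{ij}<0$, we are in case (M.2). If $z(t_0)=s_i$ and $T_i(t_0)=0$, we are in case (M.1). Otherwise we are in case (M.0).

Outside codimension $1$, we have $\ell(z(p))=0$ and $\ell(z(t))\leq1$ for all $t$, so the pair is simple. By Lemma~\ref{lem:tower}, each $\varphi_i(TR^p,\hat y)$ has a meromorphic primitive on $D_p$. So $(TR^p,\hat y)$ satisfies the Bethe equations at the roots in $D_p$. These involve only the values and first derivatives of $R^p$ at the roots, which agree with those of $R$.
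\end{proof}

\begin{claim}\label{claim:rank}
Near $0$, the map $\Psi$ has constant rank $\dim\mathcal{R}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:rank}]
At a simple pair, the $N$ numbers $(R_{i(r)}'/R_{i(r)})(s_r)$ can be varied independently. Hence the simple solutions form a submanifold of $\mathcal{R}\times\mathcal{Y}$ of dimension $\dim\mathcal{R}$. By Claim~\ref{claim:codim}, the rank of $\Psi$ is at most $\dim\mathcal{R}$ on a dense set, and so everywhere.

For the lower bound at $0$, restrict $d\Psi_0$ to the tangent vectors in which each $\psi^p$ is polynomial of degree less than $2N_p$. They form a space of dimension $\dim\mathcal{R}+\sum\ell_p$. We must show that the kernel on this space has dimension at most $\sum\ell_p$.

Fix $p$, and put $\tau=t-p$ and $\ell=\ell_p$. Let $\lambda^k$ be the first-order variation of $\log\varphi$ at the $k$th level of the tower, and let $\dot g_k$ be that of $g_k$. Then $\lambda^0=\psi^p$ and, for $i=i_k$,
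\begin{equation}\label{eq:linearized}
\dot g_k'=g_k'\lambda_i^{k-1},\qquad\qquad\lambda_j^k=\lambda_j^{k-1}-a_{ji}\,\dot g_k/g_k.
\end{equation}
Let $\mathcal{V}$ be the space of solutions of \eqref{eq:linearized} in formal Laurent series with $\lambda^0\in\CC[[\tau]]^I$. It contains $\mathcal{E}_p\times\CC^\ell$. Let $L$ be the linear map on $\mathcal{V}$ that extracts $\lambda^\ell$.

Given $\lambda^k$, the equation $\dot g_k'=g_k'(\lambda_i^k+2\dot g_k/g_k)$ determines $\dot g_k$ up to a multiple of $g_k^2$, and then $\lambda^{k-1}$ is determined. Hence $\dim\ker L\leq\ell$.

Let $\mathcal{V}^+\subset\mathcal{V}$ consist of the solutions in which $\tau^{2N_p}$ divides $\lambda^0$ and every $\dot g_k$ vanishes at $p$. Let $n$ be the order of $g_k$ at $p$, so that $1\leq n\leq N_p$. The step $\lambda^{k-1}\mapsto\lambda^k$ acts on a leading term in degree $m\geq2N_p$ by a matrix of determinant $1-2n/(n+m)\neq0$. Hence $L$ maps $\mathcal{V}^+$ bijectively onto $\tau^{2N_p}\CC[[\tau]]^I$.

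Now take a vector in the kernel, and let $v\in\mathcal{V}$ be its component at $p$. Since $\hat y$ and $R$ do not vary, $Lv$ is the variation of $R^p$, and it is divisible by $\tau^{2N_p}$. So $v-v^+\in\ker L$ for a unique $v^+\in\mathcal{V}^+$. If $v=v^+$, then $\psi^p$ has degree less than $2N_p$ and is divisible by $\tau^{2N_p}$, so $v^+=0$. Thus the kernel injects into the direct sum of the spaces $\ker L$.
\end{proof}

After shrinking $\mathcal{M}$, the map $\Psi$ is therefore a submersion onto a connected submanifold $\mathcal{C}$ of dimension $\dim\mathcal{R}$, in which the simple solutions are dense. Let $\pi:\mathcal{C}\to\mathcal{R}$ be the projection, and let $\Jac$ be its Jacobian in some holomorphic coordinates on $\mathcal{C}$. By Proposition~\ref{prop:finite}, the point $(1,y)$ is isolated in its fiber. So we may shrink $\mathcal{C}$ until $\pi$ is a finite branched covering of a neighborhood of $1$, with $\pi^{-1}(1)=\{(1,y)\}$.

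\begin{claim}\label{claim:unit}
The function $H/\Jac$ extends to a nowhere vanishing holomorphic function on $\mathcal{C}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:unit}]
Mildness is a constructible condition on $\hat y$. By Claim~\ref{claim:codim}, it holds on $\mathcal{C}$ outside an analytic subset of codimension at least $2$. By Hartogs' theorem, it suffices to work near a mild point.

There we will find $N$ holomorphic functions on $\mathcal{R}\times\mathcal{Y}$ with three properties: they vanish at all simple solutions; their differentials are independent; and at simple solutions, their Jacobian with respect to certain local coordinates on $\mathcal{Y}$ is $\pm H$. By the first two properties, they are local defining equations of $\mathcal{C}$. Their Jacobian along $\mathcal{Y}$ is then a unit times $\Jac$, and the claim follows.

At a root of type (M.0), we use the nearby simple roots as coordinates, and keep the functions $B_r$, which are holomorphic.

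Consider a root $t_0$ of type (M.1) or (M.2). Let $t_1$ be $t_0$ in the first case, and the nearby root of $\hat y_j$ in the second. Put $\tau=t-t_1$. Write the factor of $\hat y_i$ with roots near $t_0$ as
\[
\eta=\tau^{m+1}+x_m\tau^m+\dots+x_0.
\]
We use $x_0,\dots,x_m$ as coordinates, together with $t_1$ in case (M.2). Near $t_0$ we have $\varphi_i=\tau^mE/\eta^2$, where $E=\sum E_k\tau^k$ does not depend on $x$ and has $E_0\neq0$. Put
\[
\zeta=\tau\eta'-(m+1)\eta=\sum_{k\leq m}(k-m-1)x_k\tau^k,
\]
and let $\rho=\rho_0+\dots+\rho_m\tau^m$ be the remainder of $\zeta'-\zeta E'/E$ modulo $\eta$. For a simple pair, the Bethe function at a root $s$ of $\eta$ is
\[
\Big(\frac{\eta''}{\eta'}-\frac m\tau-\frac{E'}{E}\Big)(s)=\frac{\rho(s)}{(s-t_1)\,\eta'(s)}.
\]
Let $V$ be the Vandermonde determinant of the roots of $\eta$. These $m+1$ Bethe functions are obtained from $\rho_0,\dots,\rho_m$ by a matrix of determinant $\pm1/(x_0V)$. Passing from the roots to $x$ has Jacobian $\pm V$. So, at a simple solution, these two substitutions together multiply the Jacobian of the system by $\pm x_0$.

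The $\rho_k$ vanish where $x=0$. Their linear parts in $x$ are the coefficients of $\zeta'-\zeta E'/E$ modulo $\tau^{m+1}$. Hence $x_0,\rho_0,\dots,\rho_{m-1}$ have triangular linear parts with nonzero diagonal, and generate the ideal $(x_0,\dots,x_m)$. So there are holomorphic functions $\chi,\beta$, depending only on $x$ and $E$, with
\[
\rho_m\equiv x_0\chi,\qquad x_1\equiv x_0\beta\pmod{\rho_0,\dots,\rho_{m-1}}.
\]
Replace $\rho_m$ by $\chi$. At a simple solution $x_0\neq0$, so $\chi$ vanishes there, and the replacement divides the Jacobian by $x_0$. In case (M.2), the Bethe function at $t_1$ is $a_{ji}x_1/x_0$ plus a holomorphic function. Replace $x_1/x_0$ by $\beta$ in it. Near a simple solution this adds a combination of $\rho_0,\dots,\rho_{m-1}$, and so does not change the Jacobian. We now have $N$ holomorphic functions with the first and third properties.

It remains to check independence at the mild point. The differentials of $\rho_0,\dots,\rho_{m-1}$ are independent and involve only $dx$. So it suffices to vary the other functions independently by varying $R$ alone. To first order in $x$, the equations $\rho_0=\dots=\rho_{m-1}=0$ say that $\zeta\equiv-(m+1)x_0E/E_0$ modulo $\tau^{m+1}$. It follows that
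\[
\chi|_{x=0}=(m+1)^2E_{m+1}/E_0.
\]
Thus $\chi$ depends only on the jet of $R_i$ of order $m+1$ at $t_0$, and varies with its top coefficient. In case (M.2), the function at $t_1$ varies with $R_j'(t_0)$, which does not affect $\chi$. In case (M.0), $B_r$ varies with $R_{i(r)}'(t_0)$. The polynomials $R_k$ can be prescribed arbitrarily modulo $\hat\Pi^2$, so these variations can be made at one root $t_0$ at a time. This proves independence.
\end{proof}

We can now finish. The points of $\mathcal{C}$ that are not simple, or have $\Jac=0$, map into a proper analytic subset of a neighborhood of $1\in\mathcal{R}$. The real tuples $R$ in which each $R_i$ has $2N-1$ distinct real roots form an open set of real points of $\mathcal{R}$. Its closure contains $1$, since the roots may tend to infinity. Hence some sequence of such tuples tends to $1$ and avoids that analytic subset.

For $R$ in this sequence, every point of $\pi^{-1}(R)$ is a simple solution with $H\neq0$. By Proposition~\ref{prop:positive}, it is real and has $H>0$. These points tend to $(1,y)$, so $y$ is real.

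For a holomorphic function $f$ on $\mathcal{C}$, the sum $\sum_{\pi^{-1}(R)}f/\Jac$ extends holomorphically to $R=1$, since it is given by a Grothendieck residue integral \cite[\textsection5.1]{GH78}. By Claim~\ref{claim:unit}, the sum $\sum_{\pi^{-1}(R)}1/H$ is therefore bounded along our sequence. Its terms are positive, so $H$ does not tend to $0$. By Claim~\ref{claim:unit} again, $\Jac(1,y)\neq0$. The vector $(0,\dot y)$ is tangent to $\mathcal{C}$ by \eqref{eq:tangent}, and is killed by $d\pi$. Hence $\dot y=0$.
\end{proof}

\section{Osculating Schubert problems}\label{sec:schubert}

Let $J=\{i\in I:\Lambda_i=0\}$, so that $W_P$ is generated by the $s_i$ with $i\in J$. We apply Theorem~\ref{thm:rigid} to the Cartan matrix $(a_{ij})_{i,j\in J}$. The property of $W^P$ that makes this possible is that
\begin{equation}\label{eq:minimal}
u\alpha_i\text{ is a positive root for all }u\in W^P\text{ and }i\in J.
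\end{equation}

Fix $x\in X_w^\circ$ and a reduced word $\bi$ for $w$. Write $x=n_\bi(c)P$, and put
\[
Y_i(t)=\Delta_i(\exp(te)n_\bi(c))\qquad(i\in I).
\]
For $p\in\CC$, define $u_p\in W^P$ by $x\in X^{u_p}_\circ(p)$. By Corollary~\ref{cor:roots}, $u_p$ is the identity unless $p$ is a root of $\Wr_x$. Set
\[
\theta_i=\prod_p(t-p)^{\hgt(\omega_i-u_p\omega_i)}\qquad(i\in I).
\]
For each $p$, we may write
\begin{equation}\label{eq:birkhoff}
\exp(pe)\,n_\bi(c)=b\,\bar u_p\,\bar v\,b'\qquad\text{with }b\in U^-,\ v\in W_P,\ b'\in B.
\end{equation}
By Lemma~\ref{lem:order}(2), $\ord_pY_i=\hgt(\omega_i-u_pv\omega_i)$. So $\theta_i$ divides $Y_i$, and the quotient is constant for $i\notin J$. For $i\in J$, let $y_i$ be the monic multiple of $Y_i/\theta_i$, and let
\[
T_i=\prod_{j\in I}\theta_j^{-a_{ij}}=\prod_p(t-p)^{\hgt(u_p\alpha_i)-1}.
\]
The second expression follows from $\sum_ja_{ij}(\omega_j-u\omega_j)=\alpha_i-u\alpha_i$. By \eqref{eq:minimal}, each $T_i$ is a polynomial.

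\begin{lemma}\label{lem:reduction}
The pair $(T,y)$ is regular and dominant for $(a_{ij})_{i,j\in J}$.
\end{lemma}
\begin{proof}
Up to a constant, $\varphi_i(T,y)=\prod_{j\in I}Y_j^{-a_{ij}}$. By Lemma~\ref{lem:order}(3), this has degree $\hgt(w\alpha_i)-1$, which is nonnegative by \eqref{eq:minimal}.

Fix $p$, and let $\mathbf{j}=(j_1,\dots,j_m)$ be a reduced word for the element $v$ of \eqref{eq:birkhoff}. By Lemma~\ref{lem:tower}, the tuples
\[
Y^k=\Delta\big(\exp((t-p)e)\,b\,\bar u_p\,\bar s_{j_1}\cdots\bar s_{j_k}\big)
\]
form a tower for $F=1$, whose top agrees with $Y$ up to constant factors. By Lemma~\ref{lem:order}(2), its ratios vanish at $p$, and $Y_i^0/\theta_i$ is a unit at $p$. Apply the gauge transformation by $1/\theta$. The entries indexed by $I\setminus J$ become constants. After rescaling, the entries indexed by $J$ form the required tower for $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
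If all roots of $\Wr_x$ are real, then so are all roots of the $\theta_i$ and the $T_i$. By Lemma~\ref{lem:reduction} and Theorem~\ref{thm:rigid}, $y$ is real. Since the leading coefficients of the $Y_i$ are real, all the $Y_i$ are real. Thus $c$ and $\bar c$ give the same tuple $Y$, and $c=\bar c$ by Lemma~\ref{lem:recover}(2).
\end{proof}

\begin{proposition}\label{prop:transverse}
Suppose that all roots of $\Wr_x$ are real. Then no nonzero tangent vector to $X_w^\circ$ at $x$ is tangent to $X^{u_p}_\circ(p)$ for every root $p$ of $\Wr_x$.
\end{proposition}
\begin{proof}
Let $c+\eps\dot c$ represent such a tangent vector, and let $Y(\eps)$ be the corresponding tuple of polynomials over $\CC[\eps]$. The vector is also tangent to $X^{u_p}_\circ(p)$ when $p$ is not a root, since that cell is open. So for every $p\in\CC$, (G.1) and \eqref{eq:birkhoff} give
\[
\exp(pe)\,n_\bi(c+\eps\dot c)=(1+\eps\xi)\,b\,\bar u_p\,(1+\eps\eta)\,\bar v\,b'\qquad\text{with }\xi\in\mathfrak{n}^-,\ \eta\in\mathfrak{p}.
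\]
Since $\bar v\in P$, we have
\[
\mathfrak{p}=(\mathfrak{p}\cap\mathfrak{n}^-)+(\mathfrak{n}\cap\Ad(\bar v)\mathfrak{n}^-)+\Ad(\bar v)\mathfrak{b}.
\]
Decompose $\eta$ accordingly. By \eqref{eq:minimal}, the first part can be absorbed into $\xi$. The second part changes $\bar v$ to $n_{\mathbf{j}}(\eps c')$ for some $c'$. The third part only rescales the $\Delta_i$. Hence, up to invertible constants, $Y(\eps)$ is the top of the tower
\[
Y^k(\eps)=\Delta\big(\exp((t-p)e)\,(1+\eps\xi)\,b\,\bar u_p\,n_{j_1}(\eps c_1')\cdots n_{j_k}(\eps c_k')\big).
\]
In the $i$th entry, $\exp((t-p)e)$ is applied to a vector whose weights are all $\leq u_p\omega_i$, by \eqref{eq:minimal}. So Lemma~\ref{lem:order}(1) shows that each $Y_i^k(\eps)/\theta_i$ is holomorphic at $p$.

As this holds for every $p$, the polynomial $\theta_i$ divides $Y_i(\eps)$. By Lemma~\ref{lem:order}(3), $Y_i(\eps)$ has the same leading term as $Y_i$. For $i\notin J$, it follows that $Y_i(\eps)=Y_i$. For $i\in J$, the monic multiples of the $Y_i(\eps)/\theta_i$ form a regular deformation of $(T,y)$, exactly as in the proof of Lemma~\ref{lem:reduction}. By Theorem~\ref{thm:rigid}, this deformation is trivial. Thus $Y(\eps)=Y$, and $\dot c=0$ by Lemma~\ref{lem:recover}(2).
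\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x$ be a point of the intersection. It lies in a cell $X_{w'}^\circ$ with $w'\leq w$, and in cells $X_\circ^{u_j'}(t_j)$ with $u_j'\geq u_j$. The function $\delta$ is strictly increasing for the Bruhat order on $W^P$. By Corollary~\ref{cor:roots},
\[
\delta(w)=\sum_j\delta(u_j)\leq\sum_j\delta(u_j')\leq\deg\Wr_x=\delta(w')\leq\delta(w).
\]
Hence $w'=w$, each $u_j'=u_j$, and every root of $\Wr_x$ is among the $t_j$. By Theorem~\ref{thm:real}, $x$ is real. By Proposition~\ref{prop:transverse}, $T_xX_w$ injects into the direct sum of the normal spaces of the $X^{u_j}(t_j)$. Both spaces have dimension $\ell(w)$, so the intersection is transverse at $x$. Since $X_w$ is compact, the intersection is finite, and (G.2) gives the number of points.
\end{proof}

\begin{corollary}\label{cor:GB}
If $P=B$ and $(u,v;w)$ is balanced, then $c_{u,v}^w\leq1$. In particular, this holds when the inversion set of $w$ is the disjoint union of those of $u$ and $v$.
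\end{corollary}
\begin{proof}
Here $J=\emptyset$, so at a point of $X_w\cap X^u(0)\cap X^v(1)$, each $Y_i$ is a fixed multiple of $t^{\hgt(\omega_i-u\omega_i)}(t-1)^{\hgt(\omega_i-v\omega_i)}$. By Lemma~\ref{lem:recover}(2), there is at most one such point. For the last statement, note that $\delta(w)$ is the sum of $\langle\Lambda,\beta^\vee\rangle$ over the positive roots $\beta$ with $w\beta<0$.
\end{proof}

\section{$d$-complete posets and jeu de taquin}\label{sec:jdt}

In this section, we deduce Theorem~\ref{thm:jdt} from Theorem~\ref{thm:main}. The strategy is that of Purbhoo \cite{Pur10a,Pur11} for ordinary and shifted Young diagrams. We organize it with growth diagrams, as D.~Speyer does for Grassmannians \cite{Spe14}.

Let $w$ be $\Lambda$-minuscule. We need the following facts from \cite{Pro99,Ste01}; see also \cite[\textsection2]{CP12}. The interval $[\mathrm{id},w]$ in $W^P$ is the lattice of order ideals of $\mathcal{P}_w$, and we identify the two. We have $\delta(\lambda)=\ell(\lambda)=|\lambda|$. Adding an element to $\lambda$ multiplies it on the left by some $s_i$ with $\langle\lambda\Lambda,\alpha_i^\vee\rangle=1$. A {\bf standard tableau} of shape $\nu/\lambda$ is a saturated chain of order ideals from $\lambda$ to $\nu$. By the Chevalley formula, the number $f^{\nu/\lambda}$ of such tableaux is the coefficient of $\sigma_\nu$ in $\sigma_\lambda(\sum_{|\alpha|=1}\sigma_\alpha)^{|\nu/\lambda|}$.

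Fix an order ideal $\nu$ of size $n$. The map $\Wr:X_\nu\to\PP(\CC[t]_{\leq n})=\PP^n$ is a linear projection without base points, so it is finite. Since $X_\nu$ is irreducible of dimension $n$, the map is also open \cite[(3.10)]{Mum76}. Consider the simplex
\[
\Sigma=\{-\infty\leq a_1\leq\dots\leq a_n\leq+\infty\}.
\]
It maps continuously to $\PP^n$, by sending $a$ to the polynomial whose roots are the finite $a_j$. A {\bf sheet} over a closed face of $\Sigma$ is a continuous lift of this map to $X_\nu$.

\begin{lemma}\label{lem:sheets}
Let $a$ lie in the relative interior of a face of $\Sigma$.
\begin{enumerate}
\item Each point of $X_\nu$ above $a$ lies on a unique sheet over that face. Over the relative interior, the sheet stays in one cell $X_\mu^\circ$ and, for each finite $a_j$, in cells $X^{\alpha}_\circ(a_j)$ with constant $\alpha$.
\item Each sheet over a face is the restriction of a sheet over $\Sigma$.
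\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:roots}, the fiber above $a$ is a disjoint union of intersections as in Theorem~\ref{thm:main}, one for each choice of cells of the appropriate sizes. These stay transverse as $a$ moves in the relative interior, so each gives a finite covering of it. The relative interior is contractible, so the covering is trivial. At a boundary point, the limit set of a section is a connected subset of a finite fiber. Hence the section extends continuously. This proves (1).

Since $\Wr$ is open, each point above $a$ is a limit of points above the interior of $\Sigma$. So it lies on one of the finitely many sheets over $\Sigma$, and (2) follows from (1).
\end{proof}

If $\Wr_x=t^k$, then $x\in X_\beta^\circ\cap X^\alpha_\circ$ with $|\alpha|=|\beta|=k$. So $\alpha=\beta$, and $x$ is the torus-fixed point of this order ideal. A sheet $\mathsf{s}$ over $\Sigma$ therefore determines order ideals
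\[
\gamma(i,j)\coloneqq\mathsf{s}(\underbrace{-\infty,\dots,-\infty}_{i},\underbrace{0,\dots,0}_{j-i},\underbrace{+\infty,\dots,+\infty}_{n-j})\qquad(0\leq i\leq j\leq n),
\]
with $|\gamma(i,j)|=j-i$. We call this array the {\bf growth diagram} of $\mathsf{s}$.

\begin{lemma}\label{lem:local}
For $i<j$, the order ideal $\gamma(i,j)$ contains $\gamma(i,j-1)$ and $\gamma(i+1,j)$. If $\gamma(i,j)\setminus\gamma(i+1,j-1)$ consists of two incomparable elements, then $\gamma(i,j-1)\neq\gamma(i+1,j)$.
\end{lemma}
\begin{proof}
Starting from the configuration that defines $\gamma(i,j)$, move $a_j$ through $(0,+\infty)$. By Lemma~\ref{lem:sheets}, the sheet stays in a fixed $X_\beta\cap X^\alpha$ with $|\beta|=j-i=|\alpha|+1$. Comparing sizes at the two ends, we get $\gamma(i,j)=\beta\supset\alpha=\gamma(i,j-1)$. The other inclusion is symmetric.

Now move $a=a_{i+1}$ through $(-\infty,0)$ and $a'=a_j$ through $(0,+\infty)$. In the same way, the value $x$ of the sheet stays in $X_\beta^\circ\cap X_\circ^\alpha$, where $\beta=\gamma(i,j)$ and $\alpha=\gamma(i+1,j-1)$. If $\beta\setminus\alpha$ consists of two incomparable elements, then $\beta=s_ks_l\alpha$ with $a_{kl}=0$. Put $v=\bar\alpha v_\Lambda$. All weights between $\beta\Lambda$ and $\alpha\Lambda$ are extremal, so the line $x\subset V(\Lambda)$ is spanned by a vector
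\[
v+p\,f_kv+q\,f_lv+r\,f_kf_lv.
\]
The coefficients are real by Theorem~\ref{thm:real}. We claim that $r=pq$. Applying $\exp(-pf_k)\exp(-qf_l)$ gives the point of $X$ spanned by $v+(r-pq)f_kf_lv$. If $r\neq pq$, this is a point of $X_\beta^\circ$, other than the origin, fixed by the subtorus on which $\alpha_k+\alpha_l$ is trivial. That is impossible: the torus acts linearly on $X_\beta^\circ$ with roots as weights, and no root is proportional to $\alpha_k+\alpha_l$.

By Lemma~\ref{lem:order}(3), there are positive constants $\kappa_1,\kappa_2,\kappa_3$ such that $t^{-|\alpha|}\Wr_x$ is proportional to
\[
1+(\kappa_1p+\kappa_2q)\,t+\kappa_3pq\,t^2=(1-t/a)(1-t/a').
\]
Hence $pq<0$, and we may assume that $p>0>q$ throughout. As $(a,a')\to(0,+\infty)$, the coefficient of $t$ becomes positive, so $\kappa_1|p|>\kappa_2|q|$. The limit $\gamma(i,j-1)$ is then not the point spanned by $f_lv$, so it is $s_k\alpha$. As $(a,a')\to(-\infty,0)$, that coefficient becomes negative, and likewise $\gamma(i+1,j)=s_l\alpha$.
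\end{proof}

Lemma~\ref{lem:local} is S.~Fomin's local rule for jeu de taquin. Indeed, regard $\gamma(i,j)\setminus\gamma(i+1,j)$ as a hole, and $\gamma(i,j+1)\setminus\gamma(i,j)$ as the position of the label $j+1$. The lemma says that the label trades places with the hole if it covers the hole, and otherwise stays put. So for $i<k$, the tableau $(\gamma(i+1,j))_{j\geq k}$ is the slide of $(\gamma(i,j))_{j\geq k}$ into the inner corner $\gamma(i,k)\setminus\gamma(i+1,k)$.

Fix $\lambda\subseteq\nu$ of size $k$. A {\bf sheet of shape $\nu/\lambda$} is a sheet over the face $a_1=\dots=a_k$ that lies in $X^\lambda(a_1)$ when $a_1$ is finite. (For $k=0$, it is any sheet over $\Sigma$.) The configurations defining $\gamma(0,j)$ and $\gamma(k,j)$ for $j\geq k$ lie in this face. So such a sheet determines a standard tableau of shape $\nu/\lambda$ and a standard tableau of straight shape, namely
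\[
\mathsf{Skew}(\mathsf{s})\coloneqq(\gamma(0,j))_{j\geq k}\qquad\text{and}\qquad\mathsf{Straight}(\mathsf{s})\coloneqq(\gamma(k,j))_{j\geq k}.
\]

\begin{proposition}\label{prop:bijection}
The map $\mathsf{Skew}$ is a bijection from sheets of shape $\nu/\lambda$ to standard tableaux of shape $\nu/\lambda$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:main} and the Chevalley formula, there are $f^{\nu/\lambda}$ sheets. So it suffices to prove surjectivity, which we do by induction on $|\nu/\lambda|$. The case $\nu=\lambda$ is clear. Let $T$ be a standard tableau, and let $T'$, of shape $\nu'/\lambda$, be obtained by deleting its largest label. By induction, $T'=\mathsf{Skew}(\mathsf{s}')$ for a sheet $\mathsf{s}'$ with values in $X_{\nu'}\subset X_\nu$. View $\mathsf{s}'$ as a sheet over the face $a_1=\dots=a_k$, $a_n=+\infty$ of $\Sigma$. By Lemma~\ref{lem:sheets}(2), it extends to a sheet over $\Sigma$, which has $(\gamma(0,j))_{j\geq k}=T$. The restriction of this sheet to the face $a_1=\dots=a_k$ has shape $\nu/\gamma(0,k)=\nu/\lambda$.
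\end{proof}

We can now state and prove Theorem~\ref{thm:jdt} in its geometric form.

\begin{theorem}\label{thm:jdt_precise}
Let $\mathsf{s}$ be a sheet of shape $\nu/\lambda$. Then every rectification of $\mathsf{Skew}(\mathsf{s})$ equals $\mathsf{Straight}(\mathsf{s})$. Moreover, each standard tableau of shape $\mu$ equals $\mathsf{Straight}(\mathsf{s})$ for exactly $c_{\lambda,\mu}^\nu$ such sheets $\mathsf{s}$.
\end{theorem}
\begin{proof}
We may assume $k>0$. Put $T=\mathsf{Skew}(\mathsf{s})$, and let $T_0$ be any standard tableau of shape $\lambda$. By Proposition~\ref{prop:bijection} for the shape $\nu/\emptyset$, some sheet over $\Sigma$ has the concatenation of $T_0$ and $T$ as its row $(\gamma(0,j))_j$. By the same proposition for $\nu/\lambda$, this sheet restricts to $\mathsf{s}$. By Lemma~\ref{lem:local}, $\mathsf{Straight}(\mathsf{s})$ is then the rectification of $T$ in the order given by the column $(\gamma(i,k))_{i\leq k}$.

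The local rule determines each of $\gamma(i,j-1)$ and $\gamma(i+1,j)$ from the other three entries of its square. Since $\gamma(i,i)=\emptyset$, the column and $T_0$ therefore determine each other. Both are saturated chains between $\emptyset$ and $\lambda$, so every rectification order occurs for some $T_0$. This proves the first statement.

For the second, put $m=n-k$. Let $Z\subset X_\nu\times\PP^1$ be the closure of the family
\[
X_\nu\cap X^\lambda(a)=\exp(-ae)(X_\nu\cap X^\lambda)\qquad(a\in\CC).
\]
Removing $k$ copies of $a$ from the roots of $\Wr_x$ on $\PP^1$ gives a finite map $Z\to\PP^m\times\PP^1$. At each point of the fiber of $Z$ over $\infty$, we have $\deg\Wr_x\leq m$. So this fiber is an $m$-dimensional cycle supported on the union of the $X_\mu$ with $|\mu|\leq m$. It is homologous to $X_\nu\cap X^\lambda$. By (G.2), it is therefore the cycle $\sum_\mu c_{\lambda,\mu}^\nu X_\mu$.

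Choose general real numbers $a_{k+1}<\dots<a_n$. They give a point of $\PP^m$, whose preimage in $Z$ is a curve that is finite and generically unramified over $\PP^1$. Its local degree at a point $(x,\infty)$ with $x\in X_\mu^\circ$ is $c_{\lambda,\mu}^\nu$. For real $a<a_{k+1}$, its fiber over $a$ consists of the values of the sheets of shape $\nu/\lambda$. Hence each point $x\in X_\mu^\circ$ with Wronskian $\prod_{j>k}(t-a_j)$ is the limit, as $a\to-\infty$, of exactly $c_{\lambda,\mu}^\nu$ of these sheets.

By Proposition~\ref{prop:bijection} for the shape $\mu/\emptyset$, these points $x$ are labeled bijectively by the standard tableaux of shape $\mu$. The restriction of $\mathsf{s}$ to $a=-\infty$ is the sheet of $X_\mu$ through its limit $x$. So the label of $x$ is $\mathsf{Straight}(\mathsf{s})$, as desired.
\end{proof}

\begin{remark}\label{rem:cominuscule}
Chaput and Perrin also conjectured a rule for the {\bf $\Lambda$-cominuscule} elements, which are the $\Lambda$-minuscule elements of the Langlands dual group \cite[Conjecture~2.10]{CP12}. It follows from Theorem~\ref{thm:jdt} by rescaling. Let $D(u)$ be the product of the numbers $(\alpha_i,\alpha_i)/2$ over a reduced word for $u$. Identify $\alpha_i^\vee$ with $2\alpha_i/(\alpha_i,\alpha_i)$. The subword formula for the localizations of equivariant Schubert classes \cite[\textsection11.1]{Kum02} then identifies the Schubert class of $u$ for the dual group with $\sigma_u/D(u)$. Hence the structure constants of the dual group are
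\[
\frac{D(\nu)}{D(\lambda)D(\mu)}\,c_{\lambda,\mu}^\nu.
\]
When $c_{\lambda,\mu}^\nu\neq0$, the sizes of $\lambda$ and $\mu$ add up to that of $\nu$ in each connected component of $\mathcal{P}_w$. The prefactor is then the number $m_{\lambda,\mu}^\nu$ of \cite{CP12}.
\end{remark}

\end{document}
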